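\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Concentration on degenerate stationary submanifolds for fractional and classical Schr\"odinger equations}
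\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We look for positive solutions of
\[
\e^{2s}(-\Delta)^su+V(x)u=u^p\quad\text{in }\R^N
\]
that concentrate along a closed submanifold $\Gamma$ of any dimension $k$. For $s=1$, Ambrosetti, Malchiodi and Ni predicted such solutions when $\Gamma$ is a nondegenerate critical point of a weighted area. We show that nondegeneracy can be replaced by a topological condition. If $V$ is real analytic near $\Gamma$, and $\Gamma$ is an isolated critical point with nontrivial critical groups, then solutions concentrating on $\Gamma$ exist for all $\e$ outside a set of density zero. This covers every strict local minimizer and requires no symmetry. It holds for $0<s<1$ and all $p$ subcritical in dimension $N-k$, and for $s=1$ with integer $p$ in that range. The proof does not invert the linearized operator. It keeps the resonant modes as unknowns and finds a critical point by Smith theory.
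\end{abstract}

\section{Introduction}
\subsection{Background}
This paper concerns solutions of
\begin{equation}\label{eq:main}
\e^{2s}(-\Delta)^su+V(x)u=u^p,\qquad u>0,\qquad u\in H^{2s}(\R^N)\cap L^\infty(\R^N),
\end{equation}
that concentrate as $\e\to0$ on a closed submanifold of dimension $k\in\{1,\dots,N-1\}$. We put $n=N-k$ and assume
\[
V\in C_b^\infty(\R^N),\quad \inf V>0,\quad 0<s\le1,\quad p>1,\quad (n-2s)p<n+2s,
\]
with $p$ an integer if $s=1$. In particular, $p$ may be supercritical in $\R^N$.

The theory of concentration at points developed in two stages. Floer and Weinstein \cite{FW} treated nondegenerate critical points of $V$. Rabinowitz \cite{Ra}, del Pino and Felmer \cite{dPF} and Li \cite{Li} then showed that topological nontriviality is enough. D\'avila, del Pino and Wei \cite{DPW} extended both stages to $0<s<1$, and pointed to higher-dimensional concentration as a harder problem. Recently Deng, Feng, Guo and Xie \cite{DFGX} computed the Morse index and the degree of fractional multi-peak solutions at nondegenerate points, and deduced local uniqueness. Their analysis, which is our starting point, rests on the fact that only finitely many eigenvalues approach zero. We ask how much of the link between the topology of the limit problem and the existence of solutions survives when this fails.

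It fails as soon as $k\ge1$. The limit problem is then the weighted area
\[
\cA(\Gamma)=\int_\Gamma V^\theta,\qquad \theta=\frac{p+1}{p-1}-\frac n{2s}>0 .
\]
For $s=1$, Ambrosetti, Malchiodi and Ni \cite{AMN} conjectured that nondegenerate critical points of $\cA$ are concentration sets along a sequence $\e_j\to0$. This was proved for planar curves in \cite{dPKW}, for hypersurfaces in \cite{WWY}, and in general by Mahmoudi, S\'anchez and Yao \cite{MSY}. The Morse index of such layers diverges (compare \cite{MaMa}), so eigenvalues of the linearized operator keep crossing zero. These works choose $\e$ away from the resonant values, and use nondegeneracy to locate $\Gamma$ precisely enough for this choice to make sense. To our knowledge the second stage has not been reached without symmetry, even for $s=1$. It is the subject of this paper.

The profile in the normal directions is the following one; see \cite{FLS}, and \cite{Kw} for $s=1$.

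\begin{theoremletter}\label{th:A}
The equation $(-\Delta)^sw+w=w^p$ in $\R^n$ has a smooth, positive, radially decreasing solution $w\in H^{2s}$ such that the kernel of $(-\Delta)^s+1-pw^{p-1}$ in $L^2$ is spanned by $\partial_1w,\dots,\partial_nw$. If $s<1$, then $w\asymp\langle\zeta\rangle^{-n-2s}$. If $s=1$, then $w$ is a Schwartz function.
\end{theoremletter}

The function $w_\lambda=\lambda^{1/(p-1)}w(\lambda^{1/2s}\,\cdot)$ solves $(-\Delta)^sw_\lambda+\lambda w_\lambda=w_\lambda^p$. Its energy is $c_*\lambda^\theta$ with $c_*>0$, and $\frac12\int w_\lambda^2=c_*\theta\lambda^{\theta-1}$.

\subsection{Main results}
Let $\Gamma\subset\R^N$ be a smooth closed embedded $k$-dimensional submanifold that is \emph{stationary}, that is, critical for $\cA$. For a small normal section $f$ put $\Gamma_f=\{y+f(y):y\in\Gamma\}$. Let $J$ be the Jacobi operator, the Hessian of $f\mapsto\cA(\Gamma_f)$ at $0$. Let $\varphi_1,\dots,\varphi_d$ be an $L^2$-orthonormal basis of $\ker J$.

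We use the following form of the Lyapunov--Schmidt reduction of $\cA$. Choose $Y_i\in C_c^\infty(\R^N)$ with $Y_i(y+z)=\varphi_i(y)\cdot z$ for $y\in\Gamma$ and small normal $z$. For $a\in\R^d$ consider
\begin{equation}\label{eq:lagr}
(f,b)\longmapsto\int_{\Gamma_f}(V^\theta+b\cdot Y)-a\cdot b,\qquad b\in\R^d .
\end{equation}
Its Hessian at the origin, $(\varphi,\beta)\mapsto\bigl(J\varphi+\sum\beta_i\varphi_i,(\ip{\varphi}{\varphi_i})_i\bigr)$, is invertible. So for small $a$ it has a unique small critical point $(f_0(a),b_0(a))$. The \emph{reduced potential} is
\[
\cV(a)=\cA(\Gamma_{f_0(a)})-\cA(\Gamma).
\]
Since $\nabla\cV=-b_0$, its critical points correspond to the stationary submanifolds near $\Gamma$.

\begin{definition}
$\Gamma$ is of \emph{finite type} if $|\nabla\cV(a)|\ge c|a|^\nu$ near $0$ for some $c>0$ and $\nu\ge1$. It is \emph{visible} if one of the critical groups $C_q(\cV,0;\mathbb Z_2)$ is nonzero. Both conditions hold when $d=0$.
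\end{definition}

Set $\sigma=s$ if $s<1$, and $\sigma=1/2$ if $s=1$.

\begin{theorem}\label{th:main}
Let $\Gamma$ be stationary, of finite type and visible. There are $\gamma,r_0>0$ and a set $I_*\subset(0,1)$ with
\[
|(0,r)\setminus I_*|\le Cr^{1+\gamma}\qquad(0<r<1)
\]
such that the following holds. For every $\e\in I_*$, problem \eqref{eq:main} has a solution $u_\e$, and there is $\Gamma_\e=\Gamma_{f_\e}$ with $\|f_\e\|_{C^m}\le C_m\e^\gamma$ for all $m$, such that
\begin{align*}
|u_\e(y+z)-w_{V(y)}(z/\e)|&\le C\e^\gamma&&\text{for }y\in\Gamma_\e,\ z\in N_y\Gamma_\e,\ |z|\le r_0,\\
u_\e(x)&\le C\bigl(1+\dist(x,\Gamma_\e)/\e\bigr)^{-n-2\sigma}&&\text{for }x\in\R^N.
\end{align*}
\end{theorem}

For analytic potentials only topological hypotheses remain.

\begin{corollary}\label{cor:analytic}
Let $V$ be real analytic near $\Gamma$. The conclusion of Theorem~\ref{th:main} holds if $\Gamma$ is a strict local minimizer of $\cA$. It also holds if $\Gamma$ is an isolated stationary submanifold that is visible, in particular if $\deg(\nabla\cV,0)\ne0$. Here ``local'' and ``isolated'' refer to the $C^{2,\alpha}$ topology.
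\end{corollary}

For hypersurfaces we obtain an analogue of the potential well condition of \cite{dPF}. It makes no assumption on any stationary submanifold.

\begin{corollary}\label{cor:well}
Let $2\le N\le7$ and $k=N-1$. Let $\Omega$ be a smooth bounded domain with disconnected boundary and outer normal $\mathbf n$. If $V$ is real analytic in $\Omega$ and
\[
\dv_{\partial\Omega}\mathbf n+\theta\,\partial_{\mathbf n}\log V>0\quad\text{on }\partial\Omega,
\]
then the conclusion of Theorem~\ref{th:main} holds for some closed hypersurface $\Gamma\subset\Omega$.
\end{corollary}

For a shell $r_1<|x|<r_2$, the condition says that $\partial_r(r^{N-1}V^\theta)$ is negative on the inner sphere and positive on the outer one. The potential need not be radial.

\begin{remark}
Visibility cannot be dropped. Let $k\le N-2$, and let $\Gamma\subset\{x_1=0\}$ be nondegenerate and stationary in that hyperplane for a potential $V_0(x')$. Put $V^\theta=V_0^\theta+c\arctan(x_1^3)$ with $c>0$ small. Translation in $x_1$ shows that every closed stationary submanifold lies in $\{x_1=0\}$, so $\Gamma$ is isolated. But \eqref{eq:main} has no solution, since testing with $\partial_1u$ gives $\int\partial_1V\,u^2=0$.

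We do not treat non-isolated or infinitely flat critical points, nor non-integer $p$ when $s=1$. We make no claim for $\e\notin I_*$.
\end{remark}

\subsection{Main difficulties and proof strategy}
When $J$ has a kernel, one would like to solve the equation for each $a$ in a ball and then vary $a$. This cannot work, because the resonant values of $\e$ have mean relative spacing $\e^k$ and move with $a$. For a fixed $\e$, a ball on which the topology of $\cV$ can be detected is in general crossed by many resonances. We proceed in three steps.

First, we build approximate solutions to any order for the potentials $(V^\theta+b\cdot Y)^{1/\theta}$. Algebraic tails obstruct a term by term expansion, so we iterate in a class of functions with bounded conormal derivatives.

Second, we show that almost null vectors of the constrained linearization oscillate rapidly along $\Gamma$. A virial identity then shows that their eigenvalues move in one direction when $\e$ varies.

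Third, we reduce the problem to a function of $a$ and of polynomially many further variables $\xi$, including all the resonant ones. This function is almost even in $\xi$. Suppose it had no critical point for too many values of $\e$. By the second step we would get a long chain of equivariant maps between sublevel pairs, each trivial in homology. By Smith theory the composite would be trivial on the fixed set $\{\xi=0\}$, contradicting visibility.

High-order approximation combined with eigenvalue monotonicity is due to Malchiodi and Montenegro \cite{MM}; see also \cite{MaMa}. Conormal bounds are a standard tool of microlocal analysis \cite{Me}. The third step draws on perturbation from symmetry \cite{BB}, Struwe's monotonicity trick \cite{St}, and Yomdin's semialgebraic approach to near-critical points \cite{YC}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the linear estimates. Sections~\ref{sec:approx} and~\ref{sec:spec} carry out the first two steps. Section~\ref{sec:red} performs the reduction, and Section~\ref{sec:top} proves the critical point theorem. The main results are proved in Section~\ref{sec:proofs}. A Pohozaev computation is given in the appendix.

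\subsection{Notations}
\begin{itemize}
\item A \emph{family} is a collection of objects indexed by an arbitrary set, each index carrying a value of $\e$. The objects may depend smoothly on a parameter $\tau$ in a fixed closed cube. Bounds are uniform in the index and in $\tau$ for small $\e$. Since index sets are arbitrary, a statement proved for all families is uniform over bounded sets of data.
\item ``$O(\e^m)$ in $C^\infty$'' means that each derivative, including those in $\tau$, is $O(\e^m)$.
\item $\delta\in(0,1)$ is an exponent that may decrease from line to line. Neither $\delta$ nor the exponent in a bound $\e^{-C}$ depends on the order of approximation $M$.
\item $A=\e^{2s}(-\Delta)^s$, $P=A+V$, $F(u)=Pu-u^p$, and $L_u=P-pu^{p-1}$. The norm $\|\cdot\|$ is that of $L^2$, and $H^m_\e$ has the norm $\|\langle\e D\rangle^m\cdot\|$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
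\subsection{Conormal bounds}
In this section and in Section~\ref{sec:prescribed}, $V$ is the potential of a family of the following kind.

\begin{definition}
A family of pairs $(V,\Sigma)$ is \emph{admissible} if:
\begin{enumerate}
\item[(i)] $V(x,\tau)$ is bounded below by a positive constant and is bounded in $C^\infty$;
\item[(ii)] $\Sigma_\tau=\Psi_\tau(\mu\Gamma)$, where $\mu\ge1$ may depend on the index, $|D_x\Psi_\tau-I|\le\frac12$, and all derivatives of $\Psi$ in $(x,\tau)$ of positive order are bounded.
\end{enumerate}
\end{definition}

For such a family $|\Sigma\cap B_r(x)|\le Cr^k$, and the nearest point projection $\pi$ has bounded derivatives in a tube of fixed radius $3r_0$. There we write $x=y+z=y+\e\zeta$ with $y=\pi(x)$, and $w_y=w_{V(y)}(\zeta)$. Fix a cut-off $\chi(|z|)$ equal to $1$ for $|z|\le r_0$ and to $0$ for $|z|\ge2r_0$. Put
\[
K(h)=|h|^{s-N}\langle h\rangle^{-s-2\sigma},\qquad K_\e=\e^{-N}K(\cdot/\e),\qquad \varrho=K_\e*\mathbf 1_{\{\dist(\cdot,\Sigma)\le\e\}} .
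\]
Then
\[
K_\e*\varrho\le C\varrho,\qquad \varrho\le C\langle\dist(\cdot,\Sigma)/\e\rangle^{-n-2\sigma},\qquad \int_{B_1(x)}\varrho\le C\e^n,
\]
and $\varrho\asymp\langle\zeta\rangle^{-n-2\sigma}$ in the tube.

A \emph{conormal field} is either $\e\partial_{x_i}$, or a field $X\cdot\nabla_x$ or $\partial_{\tau_l}+X\cdot\nabla_x$ tangent to $\{(x,\tau):x\in\Sigma_\tau\}$, with $X$ bounded in $C^\infty$. We write $u\in\cC$ if $Z_1\cdots Z_ju=O(\varrho)$ for all $j\ge0$ and all conormal fields $Z_i$. A function on the normal bundle belongs to $\cS$ if, in local orthonormal frames,
\[
|\partial_{y,\tau}^\alpha\partial_\zeta^\beta\psi|\le C_{\alpha\beta}\langle\zeta\rangle^{-n-2\sigma-|\beta|}.
\]
We shall use three facts.
\begin{enumerate}
\item[(C1)] $u\in\cC$ if and only if $u^\flat(y,\zeta):=(\chi u)(y+\e\zeta)$ lies in $\cS$ and all derivatives of $u$ are $O(\varrho)$ where $\dist(x,\Sigma)\ge r_0/2$. Indeed, in the tube the conormal fields are generated by $\partial_y$, $\partial_\tau$, $\partial_\zeta$ and $\zeta_i\partial_{\zeta_j}$.
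\item[(C2)] If there is no parameter and $u\in\cC$, then $u(\cdot/\mu)\in\cC$ for the dilated family $(V(\cdot/\mu),\mu\Sigma)$, $\mu\ge1$, whose small parameter is $\mu\e$. This follows from (C1).
\item[(C3)] Let $\varpi=\varrho$ or $\varpi=1$. If all conormal derivatives of $u$ are $O(\varpi)$ and $u=O(\e^m\varpi)$, then they are all $O(\e^{m'}\varpi)$ for every $m'<m$. This is the Landau--Kolmogorov inequality along the flow lines, on which $\varrho$ varies by a bounded factor in unit time.
\end{enumerate}

\subsection{Resolvent estimates}
For $s<1$ the heat kernel satisfies $p_t(h)\asymp t(t^{1/2s}+|h|)^{-N-2s}$ by \cite{BG}. The same upper bound holds for $|h|^{|\alpha|}|\partial^\alpha p_t|$, because $\partial_rp_t$ is $-2\pi r$ times the kernel in dimension $N+2$. Hence, for $0<s\le1$ and $\lambda>0$, the kernel $G_\lambda$ of $(A+\lambda)^{-1}$ satisfies
\begin{equation}\label{eq:green}
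|h|^{|\alpha|}|\partial^\alpha G_\lambda(h)|\le C_\alpha K_\e(h).
\end{equation}
For $s<1$ we also have $G_\lambda\ge c\,\e^{-N}\langle h/\e\rangle^{-N-2s}$.

\begin{lemma}\label{lem:res}
If $g\in\cC$, then $P^{-1}g\in\cC$, and in the tube
\begin{equation}\label{eq:freeze}
P^{-1}g(y+\e\zeta)=\bigl((-\Delta_\zeta)^s+V(y)\bigr)^{-1}g^\flat(y,\zeta)+O(\e^\delta).
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda\ge V\ge\lambda'>0$ be constants. The maximum principle gives $G_\lambda\le P^{-1}\le G_{\lambda'}$ on nonnegative functions. So $P^{-1}$ is bounded on $\varrho L^\infty$. The function $u=P^{-1}g$ solves
\[
u-G_\lambda((\lambda-V)u)=G_\lambda g,
\]
and the operator on the left has the bounded inverse $I+P^{-1}(\lambda-V)$.

Let $\Theta_r$ be the composition of the flows of $Z_1,\dots,Z_j$ at times $r=(r_1,\dots,r_j)$. Conjugation by $\Theta_r$ turns $G_\lambda$ into the operator with kernel $G_\lambda(\Theta_rx-\Theta_rx')\det D\Theta_r(x')$. We have $|\partial_r^\alpha(\Theta_rx-\Theta_rx')|\le C|x-x'|$. By \eqref{eq:green}, all $r$-derivatives of this kernel are therefore $O(K_\e(x-x'))$. The conjugated equation thus depends smoothly on $r$ in $\varrho L^\infty$, with uniform bounds, and so does its solution $u\circ\Theta_r$. Differentiating at $r=0$ gives $u\in\cC$.

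Put $\ell=\e^{3/4}$. If $|z|\ge\ell$, both sides of \eqref{eq:freeze} are $O(\e^{1/4})$. Otherwise write $u=G_{V(y)}\bigl(g+(V(y)-V)u\bigr)$. The kernel has mass $O((\e/\ell)^{2\sigma})$ outside $B_\ell$. On $B_{2\ell}(y)$ we have $V-V(y)=O(\ell)$, and $g$ differs by $O(\ell+\ell^2/\e)$ from the extension of $g^\flat(y,\cdot)$ that is constant along $T_y\Sigma$. On that extension $G_{V(y)}$ acts as the $n$-dimensional resolvent.
\end{proof}

Fix a nonzero $\chi_0\ge0$ in $C_c^\infty([0,1))$, constant near $0$. For a normal section $c$ put
\[
\cZ[c]=m(y)\,\chi_0(|\zeta|)\,c(y)\cdot\zeta,\qquad\text{where $m(y)>0$ is defined by }\int\cZ[c]\,\nabla w_y\,d\zeta=-c_*c(y).
\]

\begin{lemma}\label{lem:fibre}
We have $w_y\in\cS$. For $g\in\cS$ there are a unique $\psi\in\cS$ and a unique normal section $c$, bounded in $C^\infty$, such that
\[
\bigl((-\Delta_\zeta)^s+V(y)-pw_y^{p-1}\bigr)\psi=g+\cZ[c],\qquad\int\psi\,\nabla w_y\,d\zeta=0 .
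\]
\end{lemma}

\begin{proof}
Let $\mathbb X=\langle\zeta\rangle^{-n-2\sigma}L^\infty(\R^n)$, and let $G$ be the resolvent on $\R^n$. The operator $Gw^{p-1}$ is compact on $\mathbb X$, because $w^{p-1}$ decays and $G$ satisfies the analogue of \eqref{eq:green}. As in Lemma~\ref{lem:res}, the conjugate $G^B$ of $G$ by an affine map $B$ depends smoothly on $B$ as an operator on $\mathbb X$.

Let $s<1$ and let $B$ be linear. Then $w\circ B=G^B((w\circ B)^p)$, and $(w\circ B)^p\to w^p$ in $\mathbb X$ as $B\to I$. Hence $w\circ B\to w$ in $\mathbb X$. The map $v\mapsto v^p$ is smooth near $w$ in $\mathbb X$, and the linearized equation is invertible on even functions by Theorem~\ref{th:A}. By the implicit function theorem, $B\mapsto w\circ B$ is smooth in $\mathbb X$. So $|\partial^\alpha w|\le C\langle\zeta\rangle^{-|\alpha|}w$, and $w_y\in\cS$. For $s=1$ this inclusion is immediate.

In integral form, the system for $(\psi,c)$ is Fredholm of index zero on $\mathbb X\times\R^n$. It is injective: if $g=0$, testing with $\nabla w_y$ gives $c=0$, and then $\psi=0$ by Theorem~\ref{th:A}. Its conjugates depend smoothly on $(B,y,\tau)$, hence so do the solutions. This says that $\psi\in\cS$.
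\end{proof}

\section{Approximate solutions}\label{sec:approx}
\subsection{Layers on a prescribed submanifold}\label{sec:prescribed}
Put $g^0=\chi w_y^p$. We call $U$ a \emph{layer} if $PU\in\cC$ and $PU-g^0=O(\e^\delta\varrho)$ for some $\delta>0$. For example, $P^{-1}g^0$ is a layer.

By Lemma~\ref{lem:res} and (C3), a layer lies in $\cC$, and $U-\chi w_y$ is $O(\e^\delta)$ together with its conormal derivatives. If $s<1$, the lower bound on $G_\lambda$ gives $P^{-1}g^0\ge c\varrho$, hence $U\asymp\varrho$. Thus for $s<1$, and also for integer $p$, the conormal derivatives of $U^{p-j}$ are $O(\varrho^{p-j})$ for $j=0,1,2$. We shall often use
\begin{equation}\label{eq:min}
\min\{\e^\delta,\varrho^p\}\le\e^{\delta(1-1/p)}\varrho .
\end{equation}
With (C3), it shows that $F(U)\in\e^\delta\cC$.

\begin{lemma}\label{lem:param}
There are linear maps $\mathcal R$ and $\mathfrak c$ with the following properties. For $g\in\cC$, we have $P\mathcal Rg\in\cC$, the normal section $\mathfrak cg$ is bounded in $C^\infty$, and for every layer $U$
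\[
L_U\mathcal Rg-g-\cZ[\mathfrak cg]\in\e^\delta\cC .
\]
\end{lemma}

\begin{proof}
Let $(\psi,c)$ be given by Lemma~\ref{lem:fibre} for $g^\flat$. Put $\mathfrak cg=c$ and
\[
\mathcal Rg=P^{-1}\bigl(g+\cZ[c]+p\chi w_y^{p-1}\psi\bigr).
\]
By \eqref{eq:freeze}, $\mathcal Rg=\chi\psi+O(\e^\delta)$. The error is $p\chi w_y^{p-1}\psi-pU^{p-1}\mathcal Rg$. It lies in $\cC$, and is both $O(\e^\delta)$ and $O(\varrho^p)$. Now apply \eqref{eq:min} and (C3).
\end{proof}

The weighted mean curvature $\cH$ of $\Sigma$ is the normal section defined by
\[
\int_\Sigma\cH\cdot X=\int_\Sigma\bigl(V^\theta\dv_\Sigma X+X\cdot\nabla V^\theta\bigr).
\]
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:poh}
If $U$ is a layer, and $X$ is a vector field supported in a unit ball with $\|X\|_{C^2}\le1$, then
\[
\e^{-n}\int F(U)\,X\cdot\nabla U=-c_*\int_\Sigma\cH\cdot X+O(\e^\delta).
\]
\end{lemma}

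\begin{proposition}\label{prop:iter}
Let $U_0$ be a layer and $M\ge2$. Put $c_0=0$ and
\[
e_j=F(U_j)-\cZ[c_j],\qquad U_{j+1}=U_j-\mathcal Re_j,\qquad c_{j+1}=c_j-\mathfrak ce_j .
\]
After finitely many steps we obtain a layer $U$ and a normal section $c$ such that
\begin{equation}\label{eq:iter}
F(U)-\cZ[c]\in\e^M\cC,\qquad c=\e\cH+O(\e^{1+\delta})\quad\text{in }C^\infty .
\end{equation}
If, at $\tau=0$, $F(U_0)\in\epsilon\,\cC$ for some numbers $\epsilon\le1$, then at $\tau=0$ we have $U-U_0\in\epsilon\,\cC$ and $c=O(\epsilon)$ in $C^\infty$.
\end{proposition}

\begin{proof}
Suppose $e_j\in\e^m\cC$ with $m\ge\delta$. The part of $e_{j+1}$ that is linear in $e_j$ lies in $\e^{m+\delta}\cC$ by Lemma~\ref{lem:param}. The Taylor remainder lies in $\e^{2m}\cC$. All the $U_j$ are layers with a common exponent, so the gain $\delta$ is the same at each step. This proves the first part of \eqref{eq:iter}, and the same induction proves the last assertion.

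By the normalization of $\cZ$,
\[
\e^{1-n}\int\cZ[c]\,X\cdot\nabla U=-c_*\int_\Sigma c\cdot X+O(\e^\delta\|c\|_\infty).
\]
Lemma~\ref{lem:poh} then gives $\int_\Sigma(c-\e\cH)\cdot X=O(\e^{1+\delta}+\e^\delta\|c\|_\infty)$. Moreover $c-\e\cH$ is bounded in $C^\infty$. By interpolation, a bound $c=O(\e^m)$ with $0\le m\le1$ implies $c-\e\cH=O(\e^{m+\delta/2})$ in $C^\infty$. Starting from $m=0$, finitely many repetitions give the second part of \eqref{eq:iter}.
\end{proof}

\subsection{Choice of the submanifold}
We return to the given $V$ and $\Gamma$. For $t\in[0,1]$ and small $b$ put
\[
V_{b,t}=e^t(V^\theta+b\cdot Y)^{1/\theta},\qquad V^{(i)}=\partial_{b_i}V_{b,t},\qquad\mathsf k=\frac{e^{-\theta t}}{c_*\e^n},
\]
and
\[
\cE_{b,t}(u)=\int\Bigl(\frac12uAu+\frac12V_{b,t}u^2-\frac{u^{p+1}}{p+1}\Bigr).
\]
Varying $t$ amounts to varying $\e$: if $v$ solves the equation with potential $e^tV$, then $e^{-t/(p-1)}v$ solves \eqref{eq:main} with $\e e^{-t/2s}$ in place of $\e$. From now on $a$ ranges over a small fixed cube centred at $0$, and $(a,t)$ plays the role of $\tau$.

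\begin{proposition}\label{prop:family}
For every $M$ there are $(f,b)=(f_0(a),b_0(a))+O(\e^\delta)$ in $C^\infty$ and a layer $U=U_{a,t}$ for $(V_{b,t},\Gamma_f)$ such that
\begin{equation}\label{eq:family}
F(U)\in\e^M\cC,\qquad\frac{\mathsf k}2\int V^{(i)}U^2=a_i+O(\e^M)\quad\text{in }C^\infty .
\end{equation}
Moreover,
\begin{equation}\label{eq:Veps}
\cV_\e(a,t):=\mathsf k\,\cE_{b,t}(U)-a\cdot b-\cA(\Gamma)=\cV(a)+O(\e^\delta)\quad\text{in }C^\infty .
\end{equation}
\end{proposition}

\begin{proof}
Given $\mathbf y=(f,b)$, apply a fixed number of steps of Proposition~\ref{prop:iter} to $U_0=P^{-1}g^0$. This defines $(U,c)$ as a function of $(\e,t,\mathbf y)$ alone. Let $c^\sharp$ be the normal section of $\Gamma$ obtained from $c(y+f(y))$ by projecting onto $N_y\Gamma$ and multiplying by the Jacobian of $y\mapsto y+f(y)$. For small $f$, the map $c\mapsto c^\sharp$ is an isomorphism. Put
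\[
\mathcal M_\e(\mathbf y)=\Bigl(\e^{-1}e^{-\theta t}c^\sharp,\ \Bigl(\frac{\mathsf k}2\int V^{(i)}U^2-a_i\Bigr)_i\Bigr),
\]
and let $\mathcal M_0$ be the $L^2$-gradient of \eqref{eq:lagr}.

If $u\in\cC$, all $\tau$-derivatives of $\int u$ are $O(\e^n)$, since $\partial_\tau\int u=\int(Zu+u\dv X)$ for $Z=\partial_\tau+X\cdot\nabla$. Combining this with $U=\chi w_y+O(\e^\delta)$ and interpolating, we get, in $C^\infty$,
\[
\frac{\mathsf k}2\int V^{(i)}U^2=\int_{\Gamma_f}Y_i+O(\e^\delta),\qquad\mathsf k\,\cE_{b,t}(U)=\int_{\Gamma_f}(V^\theta+b\cdot Y)+O(\e^\delta).
\]
With \eqref{eq:iter}, this shows that $\mathcal M_\e-\mathcal M_0=O(\e^\delta)$ in $C^\infty$ along every family $\mathbf y$ that is bounded in $C^\infty$ and small in $C^2$.

Apply this to the family $\mathbf y+\tau'\epsilon_0\mathbf h$, where $\mathbf h$ is bounded in $C^\infty$, $\tau'\in[0,1]$ is an extra parameter, and $\epsilon_0$ is a small constant. The bound on the $\tau'$-derivative gives, for $m>0$,
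\begin{equation}\label{eq:lip}
(\mathcal M_\e-\mathcal M_0)(\mathbf y+\e^m\mathbf h)-(\mathcal M_\e-\mathcal M_0)(\mathbf y)=O(\e^{m+\delta})\quad\text{in }C^\infty .
\end{equation}
Now set $\mathbf y_0=(f_0(a),b_0(a))$ and $\mathbf y_{j+1}=\mathbf y_j-D\mathcal M_0(\mathbf y_0)^{-1}\mathcal M_\e(\mathbf y_j)$. By \eqref{eq:lip} and Schauder estimates, induction gives $\mathbf y_j-\mathbf y_0=O(\e^\delta)$ and $\mathcal M_\e(\mathbf y_j)=O(\e^{(j+1)\delta})$ in $C^\infty$. Stop when $(j+1)\delta\ge M$.
\end{proof}

\section{Spectral analysis}\label{sec:spec}
Let $M\ge N+4$, and let $U$ be given by Proposition~\ref{prop:family}. Write
\[
\Sigma=\Gamma_f,\qquad\widetilde V=V_{b,t},\qquad q=pU^{p-1},\qquad L=A+\widetilde V-q .
\]
We call a real function $\phi$ \emph{almost null} if $\|\phi\|=1$, if $\phi$ lies in the spectral subspace of $L$ for $[-\e^{N+3},\e^{N+3}]$, and if $|\ip{V^{(i)}U}\phi|\le\e^{N+3}$ for all $i$. Then $\|L^j\phi\|\le1$ for all $j$. Since $\widetilde V$ and $q$ are bounded multipliers on every $H^m_\e$, it follows that $\|\phi\|_{H_\e^m}\le C_m$. In this section $\phi$ is almost null and $\gamma\in(0,1)$ is fixed.

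\begin{lemma}\label{lem:slow}
Let $\bar\mu=\e^{\gamma-1}$. If $g(\cdot/\bar\mu)\in\cC$ for the family dilated by $\bar\mu$, then $\ip\phi g=O(\e^{N+1})$.
\end{lemma}

\begin{proof}
We regard $(a,t)$ as part of the index. For a normal section $\varphi$ of $\Sigma$, write $\varphi\in C^\infty_\mu$ if $|\nabla^j\varphi|\le C_j\mu^j$ for all $j$. Put $\ell(c)=\ip\phi{\cZ[c]}$.

Let $1\le\mu\le\bar\mu$. The family dilated by $\mu$ has small parameter $h=\mu\e\le\e^\gamma$, so a sufficiently high power of $h$ is $O(\e^M)$. By (C2), $U$ is also a layer for the dilated family. The weight $\varrho$ and the map $\cZ$ are unchanged by dilation.

\smallskip\noindent\emph{Step 1: reduction to sections.}
Iterating Lemma~\ref{lem:param} in the family dilated by $\bar\mu$, we get $g=L\psi-\cZ[c]+O(\e^M\varrho)$, with $\psi=O(\varrho)$ and $c\in C^\infty_{\bar\mu}$. So it suffices to prove that $\ell(c)=O(\e^{N+1})$ for all $c\in C^\infty_{\bar\mu}$.

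\smallskip\noindent\emph{Step 2: moving the submanifold.}
Let $J'\varphi+B\beta$ be the normal part of the derivative of $\cH$ when $\Sigma$ moves with velocity $\varphi$ and $b$ with velocity $\beta$. The operator $J'$ has principal part $-\widetilde V^\theta\Delta$. The pair $(J',B)$ is a small perturbation of the surjective map $(\varphi,\beta)\mapsto e^{\theta t}(J\varphi+\sum\beta_i\varphi_i)$. So it has a uniformly bounded right inverse.

Let $\varphi\in C_\mu^\infty$, and let $\beta$ be bounded, with $\beta=0$ unless $\mu=1$. We claim that there is $r\in h^\delta C_\mu^\infty$ with
\begin{equation}\label{eq:move}
\ell(J'\varphi+B\beta+\mu^2r)=O(\e^{N+1}).
\end{equation}
Consider the submanifolds $\{y+\tau\epsilon_0\mu^{-1}\varphi(y)\}$ and the potentials $V_{b+\tau\epsilon_0\beta,t}$, for $\tau\in[0,1]$ and a small constant $\epsilon_0$. After dilation by $\mu$ they form an admissible family. Let $\Theta_\tau$ be diffeomorphisms realizing this motion. In the dilated family, start Proposition~\ref{prop:iter} from the layer
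\[
P_\tau^{-1}\bigl(g_\tau^0+(P_0U-g_0^0)\circ\Theta_\tau^{-1}\bigr),
\]
which equals $U$ at $\tau=0$. We obtain $(U^\tau,c^\tau)$ solving \eqref{eq:iter} with an error in $\e^{M+1}\cC$. By \eqref{eq:family} and the last assertion of that proposition, $U^0-U=O(\e^M\varrho)$ and $c^0=O(\e^M)$.

Differentiate at $\tau=0$. The function $\psi=\partial_\tau U^\tau$ is $O(h^{-1}\varrho)$, and in the original variables
\[
L\psi+\epsilon_0\sum_i\beta_iV^{(i)}U=\cZ[\dot c]+O(\e^{M-1}\varrho),\qquad\dot c=\epsilon_0h\mu^{-2}(J'\varphi+B\beta+\mu^2r),
\]
with $r\in h^\delta C^\infty_\mu$. The formula for $\dot c$ comes from \eqref{eq:iter}, since dilation divides $\cH$ by $\mu$. Pairing with $\phi$ gives $\ell(\dot c)=O(\e^{N+3}h^{-1})$. As $\mu^2h^{-2}=\e^{-2}$, this proves \eqref{eq:move}.

\smallskip\noindent\emph{Step 3: summing over scales.}
Suppose that $\ell=O(\e^m)$ on every family in $C^\infty_{\bar\mu}$. This is true for $m=0$. For $c\in C^\infty_{\bar\mu}$ put $c_\vartheta=e^{-\vartheta J'}c$. By parabolic estimates, $c_\vartheta\in C^\infty_{\mu(\vartheta)}$ for $0<\vartheta\le1$, where $\mu(\vartheta)=\min\{\bar\mu,\vartheta^{-1/2}\}$. We have
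\[
c=c_1+\int_0^1J'c_\vartheta\,d\vartheta ,
\]
and $c_1=J'\varphi+B\beta$ with $\varphi\in C_1^\infty$ and $\beta$ bounded. Since $C^\infty_\mu\subset C^\infty_{\bar\mu}$, \eqref{eq:move} gives
\[
|\ell(c)|\le C\e^{N+1}+C\e^m\Bigl(\e^\delta+\int_0^1\mu(\vartheta)^2(\e\mu(\vartheta))^\delta\,d\vartheta\Bigr)\le C\e^{N+1}+C\e^{m+\gamma\delta}.
\]
Finitely many repetitions complete the proof.
\end{proof}

Let $\Pi(x)$ be $\chi$ times the orthogonal projection onto $T_{\pi(x)}\Sigma$.

\begin{lemma}\label{lem:osc}
For small $\e$ we have $\|\Pi\,\e\nabla\phi\|\ge\e^{2\gamma}$.
\end{lemma}

\begin{proof}
We have $\ip{q\phi}\phi\ge\inf\widetilde V-o(1)$ and $|q|\le C\varrho^{p-1}$. So for some fixed $R$, the mass of $\phi$ in $\{|\zeta|\le R\}$ is bounded below.

Take a partition of unity $\sum\omega_i^2=1$ on $\Sigma$, subordinate to charts with normal frames. Let $\omega(|\zeta|)$ be a cut-off equal to $1$ for $|\zeta|\le R$, and put $\phi_i=\omega_i\omega\phi$. The coordinate fields $\partial_y$ differ by $O(|z|)$ from vectors in $T_y\Sigma$. If the conclusion fails, we therefore have $\|\partial_y\phi_i\|\le C(\e^{2\gamma-1}+1)$.

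Let $\tilde\phi_i$ be the mollification of $\phi_i$ in $y$ at scale $\e^{1-\gamma}$. Then $\|\tilde\phi_i-\phi_i\|\to0$. Hence $g=\sum\omega_i\omega\tilde\phi_i$ satisfies $\ip\phi g\ge c>0$. On the other hand, $\|(\e\nabla)^j\phi\|_\infty\le C_j\e^{-N/2}$ by the Sobolev inequality. By (C1), $\e^{N/2}g$ satisfies the hypothesis of Lemma~\ref{lem:slow}. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:virial}
Let $\partial=\partial_t+v\cdot\nabla_a$, where $|v|\le\e^\gamma$. For small $\e$ we have $\ip{(\partial L)\phi}\phi\le-\e^{1/2}$.
\end{proposition}

\begin{proof}
In this proof $\delta\le1/2$ may depend on $\gamma$.

\smallskip\noindent\emph{Step 1: commutators.}
Let $\mathsf b$ be a constant plus a function bounded in $C_c^\infty$. Let $m$ be one of the symbols
\[
|\eta|^{2s},\qquad|\eta|^{1-s},\qquad m_j(\eta)=\eta_j|\eta|^{s-1}.
\]
These are H\"older continuous. Since $\widehat{\mathsf b}$ decays rapidly, the Fourier transform shows that $[m(\e D),\mathsf b]=O(\e^\delta)$ from $H_\e^{l+2}$ to $H^l_\e$. We also have the elementary bound
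\[
|\eta|\,\bigl||\eta+\eta'|^{2s}-|\eta|^{2s}-2s|\eta|^{2s-2}\eta\cdot\eta'\bigr|\le C\langle\eta\rangle\,|\eta'|^{1+s}\langle\eta'\rangle .
\]
For a vector field $X$ bounded in $C_c^\infty$, it gives in the same way
\begin{equation}\label{eq:comm}
[X\cdot\nabla,A]\phi=-2s\sum_{i,j}\partial_iX_j\,(m_im_j)(\e D)\phi+O(\e^s)\quad\text{in }L^2 .
\end{equation}
If $\mathsf b$ vanishes on $\Sigma$, then $\mathsf bq=O(\e^\delta)$. From $(A+\widetilde V)(\mathsf b\phi)=\mathsf bq\phi+\mathsf bL\phi+[A,\mathsf b]\phi$ we get
\begin{equation}\label{eq:loc}
\|\mathsf b\phi\|\le C\e^\delta .
\end{equation}

\smallskip\noindent\emph{Step 2: the virial identity.}
By Proposition~\ref{prop:family}, $\partial f$ and $\partial b$ are $O(\e^\delta)$ in $C^\infty$, and hence so is $\partial\pi$. Put
\[
X=\chi\Bigl(\partial\pi-\frac z{2s}\Bigr),\qquad Z=\partial+X\cdot\nabla .
\]
Then $Z$ is a bounded combination of conormal fields. Where $\chi=1$, we have $Z|z|=-|z|/2s$ and $Z(\widetilde V\circ\pi)=\widetilde V\circ\pi+O(\e^\delta)$. Since
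\[
\lambda\partial_\lambda w_\lambda=\frac{w_\lambda}{p-1}+\frac{\zeta\cdot\nabla w_\lambda}{2s},
\]
it follows that $(p-1)ZU-U=O(\min\{\e^\delta,\varrho\})$. Therefore $Zq=q+O(\e^\delta)$. By \eqref{eq:loc}, also $\|(Z\widetilde V-\widetilde V)\phi\|\le C\e^\delta$.

Now use the identity
\[
\partial L=Z\widetilde V-Zq+[X\cdot\nabla,A]-[X\cdot\nabla,L].
\]
The last term contributes $O(\e^{-1}\|L\phi\|)$ to the quadratic form. Moreover $\ip{(\widetilde V-q)\phi}\phi=-\ip{A\phi}\phi+O(\e^{N+3})$, and $A=\sum m_j(\e D)^2$. The matrix $I-D(\chi z)-\Pi^2$ vanishes on $\Sigma$. So Step 1 gives
\begin{equation}\label{eq:virial}
\ip{(\partial L)\phi}\phi=-\|\Pi\,\mathbf m\phi\|^2+O(\e^\delta),\qquad\mathbf m=(m_j(\e D))_j .
\end{equation}

\smallskip\noindent\emph{Step 3: conclusion.}
Since $\e D=|\e D|^{1-s}\mathbf m$, we have
\[
\|\Pi\,\e D\phi\|^2=\ip{\Pi\,\mathbf m\phi}{|\e D|^{1-s}\Pi\,\e D\phi}+O(\e^\delta)\le C\|\Pi\,\mathbf m\phi\|+C\e^\delta .
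\]
Lemma~\ref{lem:osc}, applied with the exponent $\delta/10$, gives $\|\Pi\,\mathbf m\phi\|^2\ge c\,\e^{4\delta/5}$. This dominates the error in \eqref{eq:virial}, and also $\e^{1/2}$.
\end{proof}

\section{Finite-dimensional reduction}\label{sec:red}
Let $\varrho_0=\langle x\rangle^{-N-2\sigma}$, so that $c\,\e^{n+2\sigma}\varrho_0\le\varrho\le C\varrho_0$.

\begin{proposition}\label{prop:red}
There is $C_0\ge1$ such that the following holds for every $M\ge C_0$ and all small $\e$. There are an integer $D\le\e^{-C_0}$, symmetric $D\times D$ matrices $S(a,t)$, and a smooth function
\[
\cF(a,\xi,t)=\cV_\e(a,t)+\tfrac12\ip{S(a,t)\xi}\xi+R(a,\xi,t),\qquad\xi\in\R^D,\ |\xi|\le\e^{C_0},
\]
with these properties.
\begin{enumerate}
\item[(R1)] $\cV_\e=\cV+O(\e^\delta)$ in $C^\infty$, and $\|S\|_{C^1}\le\e^{-C_0}$.
\item[(R2)] $|R|+|\nabla_{a,t}R|+|\xi||\nabla_\xi R|\le\e^{-C_0}(|\xi|^3+\e^M)$.
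\item[(R3)] Fix $\gamma>0$. For small $\e$, if $|v|\le\e^\gamma$ and $|S\xi|\le\e^{C_0}|\xi|$, then
\[
\ip{(\partial_t+v\cdot\nabla_a)S\,\xi}\xi\le-|\xi|^2 .
\]
\item[(R4)] Every critical point of $\cF(\cdot,\cdot,t)$ gives a solution $U_{a,t}+\phi$ of $Au+e^tVu=u^p$, with $|\phi|\le C\e\varrho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathbb B=\varrho_0L^\infty$ and $\mathbb D=\{\phi\in\mathbb B:A\phi\in\mathbb B\}$. For $\Phi=(\phi,\beta)\in\mathbb D\times\R^d$ with norm at most $\e^{N+3}$, put
\[
\mathcal L(\Phi;a,t)=\mathsf k\,\cE_{b+\beta,t}(U+\phi)-a\cdot(b+\beta)-\cA(\Gamma).
\]
If $s<1$, then $|\phi|\le C\e U$. So in all cases the gradient of $\mathcal L$ with respect to $L^2\times\R^d$ is a smooth map into $\mathbb B\times\R^d$. Its derivatives of order at most three in $(\Phi,a,t)$ are bounded by $\e^{-C}$. By \eqref{eq:family}, its value at $\Phi=0$ is $O(\e^{M-C})$, together with its first derivatives in $(a,t)$. The Hessian at $\Phi=0$ is
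\[
\mathbb L=\mathsf k\begin{pmatrix}L&(V^{(i)}U)_i\\ (\ip{V^{(i)}U}{\cdot})_i&\frac12\int\partial_b^2V_{b,t}\,U^2\end{pmatrix}.
\]

\smallskip\noindent\emph{Step 1: the splitting.}
Let $m_0=\frac12\inf V$. Fix $\chi_1\ge0$ in $C_c^\infty$ such that $\widetilde V-q\ge m_0-\chi_1$ for all $(a,t)$ and small $\e$. Let $X_1$ be the span of the eigenfunctions of $A+m_0-\chi_1$ with eigenvalues at most $m_0/2$. The Birman--Schwinger principle gives $\dim X_1\le C\e^{-N}$. On $X_1^\perp$ we have $\ip{L\phi}\phi\ge\frac{m_0}2\|\phi\|^2$.

Suppose that $(A+\mathsf w)\phi=g$, where $\mathsf w$ is bounded and $\mathsf w\ge m_0/2$ outside a fixed ball $B'$. Then $|\phi|\le G_{m_0/2}(|g|+C\mathbf 1_{B'}|\phi|)$. Iterating this finitely many times gives
\[
\|\phi\|_{\mathbb B}\le C\e^{-N/2}\|\phi\|+C\|g\|_{\mathbb B}.
\]
Hence the orthogonal projection onto $X_1$ maps $\mathbb B$ to $\mathbb D$ with norm at most $\e^{-C}$. The same holds for the inverse of the compression of $L$ to $X_1^\perp$.

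Identify $X_1\times\R^d$ isometrically with $\R^D$. Let $\mathcal T\xi\in\xi+X_1^\perp$ be determined by $\mathbb L\mathcal T\xi\in\R^D$, and put $S\xi=\mathbb L\mathcal T\xi$. For $C_0$ large and $|\xi|\le\e^{C_0}$, the contraction principle solves the $X_1^\perp$-component of $\nabla\mathcal L=0$. The solution satisfies
\[
\Phi(a,\xi,t)=\mathcal T\xi+O\bigl(\e^{-C}(|\xi|^2+\e^M)\bigr).
\]
Define $\cF=\mathcal L(\Phi(a,\xi,t);a,t)$. The first derivatives of $\cF$ are the partial derivatives of $\mathcal L$ at $\Phi(a,\xi,t)$. Likewise, for every derivative $\partial$ in $(a,t)$,
\begin{equation}\label{eq:dS}
\ip{(\partial S)\xi}\xi=\ip{(\partial\mathbb L)\mathcal T\xi}{\mathcal T\xi}.
\end{equation}
Taylor's formula and \eqref{eq:Veps} now give (R1) and (R2).

At a critical point of $\cF$, the pair $(U+\phi,b+\beta)$ is critical for $(u,b')\mapsto\mathsf k\cE_{b',t}(u)-a\cdot b'$. Therefore $0=\nabla_a\cF=-(b+\beta)$, which proves (R4).

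\smallskip\noindent\emph{Step 2: proof of \textup{(R3)}.}
Normalize $\Phi=(\phi,\beta)=\mathcal T\xi$ to have norm $1$. Then $|\xi|\le1$ and $\|\mathbb L\Phi\|\le\e^{C_0}$. Let $e_1,\dots,e_d$ be the standard basis of $\R^d$. Differentiating \eqref{eq:family} in $a_j$ gives
\[
\mathbb L(\partial_{a_j}U,\partial_{a_j}b)=(0,e_j)+O(\e^{M-C}).
\]
Pairing with $\Phi$, we obtain $|\beta|\le\e^{C_0-C}$. It follows that $\|L\phi\|+\sum_i|\ip{V^{(i)}U}\phi|\le\e^{C_0-C}$. By the spectral theorem, $\phi$ lies within $\e^{C_0-C}$ of an almost null function. For $C_0$ large, \eqref{eq:dS} and Proposition~\ref{prop:virial} give
\[
\ip{(\partial S)\xi}\xi\le-\mathsf k\,\e^{1/2}+o(1)\le-1 .\qedhere
\]
\end{proof}

\section{A critical point theorem}\label{sec:top}
All homology groups have coefficients in $\mathbb Z_2$. Let $B\subset\R^d$ be a closed ball, and let $\mathbb Z_2$ act on $B\times\R^D$ by $\xi\mapsto-\xi$. We need the following consequence of Smith theory; see \cite{Br} for background.

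\begin{lemma}\label{lem:smith}
Let $P_0\to P_1\to\dots\to P_l$ be equivariant maps between pairs of invariant open subsets of $B\times\R^D$, where $l=d+D+3$. If each map is zero in homology, then the composite is zero on the homology of the fixed pairs.
\end{lemma}

\begin{proof}
The Borel homology of a fixed pair is $H_*(P_i^{\rm fix})\otimes H_*(\R P^\infty)$. Let $\alpha\in H_q(P_0^{\rm fix})$, and let $x_j$ generate $H_j(\R P^\infty)$. Let $\alpha_{i,j}\in H^{\mathbb Z_2}_{q+j}(P_i)$ be the image of $\alpha\otimes x_j$, and put $\alpha_{i,-1}=0$. In the Gysin sequence
\[
H_{q+j}(P_i)\longrightarrow H^{\mathbb Z_2}_{q+j}(P_i)\longrightarrow H^{\mathbb Z_2}_{q+j-1}(P_i),
\]
the second map sends $\alpha_{i,j}$ to $\alpha_{i,j-1}$. So if $\alpha_{i,i-1}=0$, then $\alpha_{i,i}$ comes from ordinary homology, and hence $\alpha_{i+1,i}=0$. By induction, $\alpha_{l,l-1}=0$.

The action is free off the fixed set and the dimension is $d+D$. So the inclusion of the fixed pair is an isomorphism in Borel homology in degrees above $d+D+1$. Therefore $\alpha$ maps to zero in $H_q(P_l^{\rm fix})$.
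\end{proof}

\begin{theorem}\label{th:top}
Suppose that $|\nabla\cV|\ge c|a|^\nu$ near $0$ and $C_*(\cV,0)\ne0$. Let $\cF$ satisfy \textup{(R1)--(R3)} with $D\le\e^{-C_0}$ and $M=60C_0$. Put $\gamma=\delta/(8\nu)$ and $\rho=\e^{20C_0}$, and let $r_*>0$ be a suitable small constant. Then, for all $t\in[0,1]$ outside a set of measure $O(\e^\gamma)$, the function $\cF(\cdot,\cdot,t)$ has a critical point in
\[
\mathcal Q=\{|a|\le r_*/2,\ |\xi|\le\rho\}.
\]
\end{theorem}

\begin{proof}
Call $t$ \emph{bad} if there is no such critical point. The bad set is open. Put
\[
r=\e^{4\gamma},\qquad\kappa=\e^{2\gamma},\qquad\Lambda=\e^{-3\gamma},\qquad\eta=\rho^{5/2}.
\]
It suffices to show that the bad set has measure $O(\e^{2\gamma})$ in each interval $I\subset[0,1]$ of length $\e^\gamma$.

On $\{|a|\le2r\}\times I$, the function $\cV_\e$ is as close as any prescribed power of $\e$ to a Taylor polynomial of fixed degree. We glue in this polynomial with a cut-off and put the difference into $R$. So we may assume that $\cV_\e$ is a polynomial of bounded degree on $\{|a|\le r\}\times I$. We still have $\|\cV_\e-\cV\|_{C^1}\le C\e^\delta$, and (R2) holds up to a factor $2$.

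\smallskip\noindent\emph{Step 1: a minimax value.}
By Sard's theorem, choose $r_*$ small so that the boundary of $B=\overline{B_{r_*}}$ is transverse to $\{\cV=0\}$. Choose $e_*>0$ so that the tangential gradient of $\cV$ on $\partial B$ does not vanish where $|\cV|\le e_*$. Let $B^\pm=B\cap\{\cV\le\pm e_*\}$. Using pseudo-gradient fields tangent to $\partial B$, Morse theory \cite{Ch} gives $H_*(B^+,B^-)\cong C_*(\cV,0)$. Fix a class $\alpha\ne0$ in this group, and let
\[
h(t)=\inf_{\mathfrak z\in\alpha}\ \max_{\operatorname{supp}\mathfrak z}\ \cV_\e(\cdot,t),\qquad W=\cV_\e-h .
\]
The same minimax for $\cV$ equals $0$. So $h$ and its Lipschitz constant are $O(\e^\delta)$. By the deformation lemma, $h(t)$ is the value of $\cV_\e(\cdot,t)$ at an interior critical point. This point lies in $\{|a|<r\}$, because $r^\nu=\e^{\delta/2}$.

\smallskip\noindent\emph{Step 2: a semialgebraic inequality.}
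We use cell decomposition, definable choice and the monotonicity theorem, with bounds that depend only on the degree and the dimension \cite{YC}. The graph of $h$ lies in the set of critical values of a polynomial family. That set is semialgebraic with finite fibres, and $h$ is continuous. So $h$ is semialgebraic of bounded complexity.

Call $t\in I$ \emph{regular} if $h$ is $C^1$ near $t$ and
\begin{equation}\label{eq:regular}
|\partial_tW|\le\kappa|\nabla_aW|+\Lambda(|W|+\eta)\qquad\text{for all }|a|\le r .
\end{equation}
On the set where \eqref{eq:regular} fails, choose a violating point $a(t)$, semialgebraic of bounded complexity. Put $\omega(t)=W(a(t),t)$. Up to finitely many points, this set is a union of boundedly many intervals on which $\omega$ and the components of $a$ are $C^1$ and monotone. Since $\omega'=\partial_tW+\nabla_aW\cdot a'$, at each point either $|a'|>\kappa$ or $|\omega'|>\Lambda(|\omega|+\eta)$. Hence the nonregular set has measure at most
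\[
C\Bigl(\frac r\kappa+\frac{\log(1/\eta)}\Lambda\Bigr)\le C\e^{2\gamma}.
\]
Up to measure $O(\e^{2\gamma})$, the interval $I$ is thus covered by $O(\e^{-2\gamma})$ compact intervals $I'$ of regular points, each of length at most $1/\Lambda$. It remains to show that the bad set has measure $O(\e^{9C_0})$ in each $I'$.

\smallskip\noindent\emph{Step 3: an equivariant flow.}
There is a smooth vector field $v(a,t)$ on $B\times I'$, tangent to $\partial B$ and zero where $|\cV|\ge e_*/2$, such that $|v|\le2\kappa$ and
\begin{equation}\label{eq:v}
\partial_tW+v\cdot\nabla_aW<2\Lambda(|W|+\eta)-\e\,\mathbf 1_{\{|a|\ge r_*/2\}} .
\end{equation}
Indeed, \eqref{eq:v} is open and convex in $v$, so it suffices to solve it pointwise and use a partition of unity. Where $|\cV|\ge e_*/4$, take $v=0$. Elsewhere, take $v$ of length $\kappa$ opposite to $\nabla_aW$, using the tangential gradient on $\partial B$, and take $v=0$ if the gradient vanishes. For $|a|\le r$ this works by \eqref{eq:regular}. For $|a|\ge r$ it works because $\partial_tW=O(\e^\delta)$, while $\kappa r^\nu\ge\e^{3\delta/4}$.

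Let $T=\e^{-4C_0}$, and consider the equivariant flow
\begin{equation}\label{eq:flow}
\dot a=v(a,t),\qquad\dot\xi=-T\,S(a,t)\xi .
\end{equation}
Put $Q=W+\frac12\ip{S\xi}\xi$ and $S'=(\partial_t+v\cdot\nabla_a)S$. Use (R3) if $|S\xi|\le\e^{C_0}|\xi|$, and (R1) otherwise. In both cases
\[
\ip{S'\xi}\xi\le-|\xi|^2+T|S\xi|^2 .
\]
Also $2\Lambda|W|\le2\Lambda|Q|+\Lambda^2|S\xi|^2+\frac14|\xi|^2$, and $\Lambda^2\le T/2$. So along \eqref{eq:flow},
\[
\dot Q\le2\Lambda(|Q|+\eta)-\tfrac14|\xi|^2-\e\,\mathbf 1_{\{|a|\ge r_*/2\}} .
\]
Let $\widetilde Q=Q+\chi_2(\xi/\rho)R$, where $\chi_2$ is a radial cut-off equal to $1$ on $B_1$ and supported in $B_2$. Then $\widetilde Q=\cF-h$ for $|\xi|\le\rho$. By (R2), $|\widetilde Q-Q|\le C\e^{9C_0}\eta$, and the derivative of $\widetilde Q-Q$ along \eqref{eq:flow} is $O(\e^{4C_0}\eta)$. Hence
\begin{equation}\label{eq:decay}
\dot{\widetilde Q}\le3\Lambda(|\widetilde Q|+\eta)-\tfrac14|\xi|^2-\e\,\mathbf 1_{\{|a|\ge r_*/2\}} .
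\end{equation}
Let $t_0=\min I'$ and $\Xi(y)=\operatorname{sgn}(y)\log(1+|y|/\eta)$. Define
\[
\mathsf q=\Xi(Q)-3\Lambda(t-t_0),\qquad\tilde{\mathsf q}=\Xi(\widetilde Q)-3\Lambda(t-t_0).
\]
Both are nonincreasing along \eqref{eq:flow}, and $|\mathsf q-\tilde{\mathsf q}|\le\epsilon_1:=\e^{8C_0}$.

\smallskip\noindent\emph{Step 4: the chain of pairs.}
Let $l=d+D+3$ and $\Delta=40e^6\eta/\rho^2$, so that $l\Delta=O(\e^{9C_0})$ and $2l\epsilon_1\le1$. Suppose that the bad set has measure at least $2l\Delta$ in $I'$. Choose $t_0<t_1<\dots<t_l$ in $I'$ such that each $[t_i,t_{i+1}]$ contains a compact set $E_i$ of bad times with $|E_i|\ge\Delta$. Define pairs of subsets of $B\times\R^D$ by
\[
P_i=\bigl(\{\mathsf q(\cdot,t_i)<1+2i\epsilon_1\},\ \{\mathsf q(\cdot,t_i)<-5+2i\epsilon_1\}\bigr).
\]
The flow \eqref{eq:flow} gives equivariant maps $P_i\to P_{i+1}$.

\emph{The composite is nonzero on the homology of the fixed pairs.} On $\{\xi=0\}$ the flow is an isotopy of $B^+$ that fixes $B^-$, and the fixed pairs lie in $B^+$. By the definition of $h(t_0)$, the larger set of $P_0^{\rm fix}$ contains a cycle representing $\alpha$. The smaller set contains $B^-$. The image of this cycle under the flow still represents $\alpha$. If it vanished in $H_*(P_l^{\rm fix})$, then by the exact sequence of the triple, $\alpha$ would have a representative in the smaller set of $P_l^{\rm fix}$. On that set $\Xi(W)<-5+1+3=-1$. This contradicts the definition of $h(t_l)$.

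\emph{Each map $P_i\to P_{i+1}$ is zero in homology.} Let $\chi_3\ge0$ be a cut-off equal to $1$ on $\mathcal Q$, with compact support in the interior of $B\times\R^D$. Add the field $-T'\chi_3\nabla_{a,\xi}\widetilde Q$ to \eqref{eq:flow}, where $T'\ge0$. Inequality \eqref{eq:decay} persists, so $\tilde{\mathsf q}$ is still nonincreasing. Since $|\mathsf q-\tilde{\mathsf q}|\le\epsilon_1$, the new flow maps $P_i$ to $P_{i+1}$. Varying $T'$ gives a homotopy of maps of pairs.

On the compact set $\mathcal Q\times E_i$ the gradient of $\widetilde Q$ does not vanish. Outside $\mathcal Q$, the last two terms of \eqref{eq:decay} add up to at most $-\rho^2/4$. So for large $T'$,
\[
\dot{\widetilde Q}\le3\Lambda(|\widetilde Q|+\eta)-\rho^2/4\qquad\text{everywhere, for }t\in E_i .
\]
As long as $-6\le\tilde{\mathsf q}\le3$, we have $|\widetilde Q|+\eta\le e^6\eta$. During $E_i$ the function $\tilde{\mathsf q}$ then decreases at a rate of at least $\rho^2/(4e^6\eta)=10/\Delta$. Every trajectory starting in the larger set of $P_i$ therefore reaches $\tilde{\mathsf q}\le-6$. It ends in the smaller set of $P_{i+1}$, so the map is zero in homology.

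These two facts contradict Lemma~\ref{lem:smith}. Hence the bad set has measure less than $2l\Delta$ in $I'$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Proposition~\ref{prop:red} with $M=60C_0$, and then Theorem~\ref{th:top}. For all $t\in[0,1]$ outside a set of measure $O(\e^\gamma)$, we get a critical point $(a,\xi)$ with $|\xi|\le\rho$. By (R1) and (R2), $|\nabla\cV(a)|\le C\e^\delta$, so $|a|\le C\e^{\delta/\nu}$. Hence $f$ and $b$, evaluated at this $(a,t)$, are $O(\e^{\delta/\nu})$, together with all derivatives of $f$ along $\Gamma$.

By (R4), $u=U+\phi$ solves $Au+e^tVu=u^p$, with $|u|\le C\varrho$ and $u=\chi w_y+O(\e^\delta)$. If $s<1$, then $u\ge c\varrho>0$. If $s=1$, then $u_-=O(\e^\delta)$. Testing with $u_-$ gives $\int e^tVu_-^2\le\|u_-\|_\infty^{p-1}\int u_-^2$. So $u_-=0$, and $u>0$ by the maximum principle.

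The function $e^{-t/(p-1)}u$ solves \eqref{eq:main} with the parameter $\e'=\e e^{-t/2s}$, and
\[
e^{-t/(p-1)}w_{e^tV(y)}(z/\e)=w_{V(y)}(z/\e').
\]
So the stated estimates hold, after decreasing $\gamma$ if necessary. The exceptional values of $\e'$ in $[\e e^{-1/2s},\e]$ have measure $O(\e^{1+\gamma})$. Summing over $\e=e^{-j/2s}$ with $j$ large completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
By analytic elliptic regularity, $\Gamma$ and the $\varphi_i$ are analytic. So the $Y_i$ are analytic near $\Gamma$, and the analytic implicit function theorem shows that $\cV$ is analytic; see \cite{Si1}. If $0$ is an isolated critical point of $\cV$, the \L ojasiewicz inequality gives $|\nabla\cV|\ge c|a|^\nu$. The degree of $\nabla\cV$ at $0$ is the Euler characteristic of $C_*(\cV,0)$, so a nonzero degree implies visibility.

If $\Gamma$ is a strict local minimizer, then $\cV(a)>0$ for small $a\ne0$. The gradient inequality $|\nabla\cV|\ge c|\cV|^\vartheta$ shows that $0$ is an isolated critical point, and $C_0(\cV,0)=\mathbb Z_2$.
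\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:well}]
Let $O$ be the union of the bounded components of $\R^N\setminus\overline\Omega$. It is nonempty. Minimize $\int_{\partial^*E}V^\theta$ among sets of finite perimeter with $O\subset E\subset O\cup\overline\Omega$. The minimizers form a compact set in $L^1$, so we may choose one of largest volume.

The functional is the perimeter for the metric $V^{2\theta/(N-1)}dx^2$, in which $\partial\Omega$ is strictly mean convex. By the barrier principle and the regularity theory for $N\le7$ \cite{Si2}, $\partial E$ is a smooth closed hypersurface in $\Omega$. Let $\Gamma$ be one of its components. It is a local minimizer of $\cA$, so $J\ge0$ and $\cV\ge0$. As $J$ is a scalar operator on a connected manifold, either $d=0$, or $d=1$ and $\varphi_1$ has no zeros.

If $d=0$, Theorem~\ref{th:main} applies. Let $d=1$. If $\cV\equiv0$, then replacing $\Gamma$ by $\Gamma_{f_0(a)}$, where $f_0(a)=a\varphi_1+o(a)$, gives a minimizer of larger volume for one sign of $a$. This is impossible. So $\cV$ is a nonzero, nonnegative analytic function of one variable. It has a strict minimum of finite order at $0$, and Theorem~\ref{th:main} applies again.
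\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:poh}}
Let $s<1$, and let $C_{N,s}$ be the constant in the singular integral for $(-\Delta)^s$. Differentiating $\frac12\ip{AU}U$ along the flow of $X$ gives, with $h=x'-x$,
\[
\int AU\,X\cdot\nabla U=\frac{C_{N,s}\,\e^{2s}}4\iint\frac{(U(x')-U(x))^2}{|h|^{N+2s}}\,\mathcal B(x,x')\,dx\,dx',
\]
where
\[
\mathcal B=(N+2s)\frac{(X(x')-X(x))\cdot h}{|h|^2}-\dv X(x)-\dv X(x').
\]
The kernel $\mathcal B$ is bounded, and vanishes unless $x$ or $x'$ lies in the support of $X$. Moreover,
\[
|U(x')-U(x)|\le C\min\{1,|h|/\e\}\,(\varrho(x)+\varrho(x')).
\]
Put $\ell=\e^{3/4}$. Since $\int_{B_1(x)}\varrho\le C\e^n$ for all $x$, the regions $|h|\ge\ell$ and $\dist(x,\Sigma)\ge\ell$ contribute $O(\e^n(\e/\ell)^{2s})$.

In the remaining region let $y=\pi(x)$. On $B_{2\ell}(y)$, the function $U$ differs by $O(\e^\delta)$ from the extension of $w_y$ that is constant along $T_y\Sigma$. The same holds for $\e\nabla U$. Replace $U$ by this extension, replace $X$ by its linearization at $y$, and replace $dx$ by $\e^n\,dy\,d\zeta$. Then extend the integrals to all $h$ and $\zeta$. The total error is $O(\e^{n+\delta})$.

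In the resulting flat integral, only the diagonal entries of $DX(y)$ contribute, by symmetry. For a tangential direction $i$, write
\[
(N+2s)\,h_i^2\,|h|^{-N-2s-2}=-h_i\,\partial_i|h|^{-N-2s}.
\]
Integration by parts in $h_i$ shows that $(N+2s)h_i^2/|h|^2$ may be replaced by $1$. These factors add up to $N+2s$ over all $i$, so each normal one may be replaced by $(n+2s)/n$. Put $T_y=\|(-\Delta)^{s/2}w_y\|^2$ and $\dv^\perp X=\dv X-\dv_\Sigma X$. We obtain
\[
\e^{-n}\int AU\,X\cdot\nabla U=\int_\Sigma\frac{T_y}2\Bigl(-\dv_\Sigma X-\frac{n-2s}n\dv^\perp X\Bigr)+O(\e^\delta).
\]
For $s=1$ the same formula follows from
\[
\int AU\,X\cdot\nabla U=\e^2\int\Bigl(DX\,\nabla U\cdot\nabla U-\frac12\dv X\,|\nabla U|^2\Bigr).
\]
The remaining terms are
\[
\int(VU-U^p)\,X\cdot\nabla U=-\int\Bigl(\frac{VU^2}2-\frac{U^{p+1}}{p+1}\Bigr)\dv X-\frac12\int U^2\,X\cdot\nabla V .
\]
In these we may replace $U$ by $\chi w_y$, and evaluate $V$, $X$ and their derivatives at $y$, with an error $O(\e^{n+\delta})$. The total coefficient of $\dv^\perp X$ is then
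\[
-\frac{n-2s}{2n}\,T_y-\frac{V(y)}2\int w_y^2+\frac1{p+1}\int w_y^{p+1}.
\]
It vanishes by the Pohozaev identity for $w_y$. The coefficient of $\dv_\Sigma X$ is $-c_*V^\theta$, and that of $X\cdot\nabla V$ is $-c_*\theta V^{\theta-1}$. This proves the lemma.\qed

\end{document}
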